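\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{conjecture}[lemma]{Conjecture}

\DeclareMathOperator{\vcd}{VC-dim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sign}{sign}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Prob}{\mathbb{P}}

\title{Random partitions and asymptotic dimension of VC classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study set families of VC-dimension $d$, metrized by the measure of the
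symmetric difference, at scales much smaller than their diameter. We prove
that at every scale $\Delta$ such a family has a random partition into parts
of diameter at most $\Delta$ which separates two sets at distance $\rho$ with
probability $O(d\rho/\Delta)$. The bound is optimal, and it depends neither on
the number of sets nor on the measure. It extends to families of functions of
bounded pseudo-dimension in $L_p$, $1\le p<\infty$. It follows that finiteness
of the VC-dimension is equivalent to uniform padded decomposability and to
uniform Markov type 2, and that all partial cubes of finite VC-dimension have
Hilbert compression 1. In contrast, we construct a locally finite ample
partial cube of VC-dimension 2 and infinite asymptotic dimension. Hence
Wright's theorem on CAT(0) cube complexes does not extend to ample sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

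A measure $\mu$ on a set $U$ turns a family $\cS\subseteq 2^U$ into a metric
space, the distance between $A$ and $B$ being $\mu(A\sd B)$. Every finite
subset of $L_1$ is of this form, so one can expect good metric behavior only
under a combinatorial restriction on $\cS$. The classical restriction is a
bound $d$ on the \emph{VC-dimension} \cite{VaCh}. By the \emph{packing lemma}
of Dudley and Haussler \cite{Du,Hau}, $\cS$ then contains at most
$(C\mu(U)/\Delta)^{d}$ sets at pairwise distances at least $\Delta$, where
$0<\Delta\le\mu(U)$ and $C$ is an absolute constant. In this sense $\cS$ is
$d$-dimensional at the scale of the whole ground set. The lemma deteriorates
when $\Delta$ is small compared to $\mu(U)$, and it cannot be localized: the
family of all singletons has VC-dimension 1 and contains arbitrarily many
equidistant sets.

Metric geometry has notions of dimension which tolerate such branching. The
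probabilistic ones are \emph{separating} and \emph{padded random partitions}.
They exist with bounded parameters in normed spaces of bounded dimension
\cite{CCGGP}, in doubling spaces \cite{GKL}, and in graphs excluding a minor
\cite{KPR}, and they control Lipschitz extension and embeddings into Hilbert
space \cite{LeNa,KLMN,DLP}; see \cite{Na} for a survey. The deterministic ones
are the \emph{asymptotic dimension} and the \emph{Nagata dimension}
\cite{LaSc}. Finite Nagata dimension implies the existence of padded
partitions \cite{NaSi}.

For set families these notions have been studied in special cases. Families of
VC-dimension 1 give tree metrics. A median graph, that is, the 1-skeleton of a
CAT(0) cube complex, is a set family whose VC-dimension is the dimension $d$ of
the complex. For finite $d$, Campbell and Niblo \cite{CaNi} proved that it has
Hilbert compression 1, and Wright \cite{Wr} proved that its asymptotic
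dimension is at most $d$. Wright's theorem needs no bound on the degrees.
Median graphs are the first members of a chain of classes: they are
\emph{ample} \cite{La,BCDK}, ample families are tope graphs of complexes of
oriented matroids \cite{BCK}, and those are partial cubes. For a general family
of $n$ sets, the best parameters known to us are $O(\log n)$, which holds in
every metric space \cite{Ba}, and $O(d\log(2\mu(U)/\Delta))$, which follows by
applying the same method to a net given by the packing lemma. This leaves two
questions: \emph{does the VC-dimension alone bound the parameters of random
partitions at all scales, and does it bound the asymptotic dimension?} We do
not know of a place where they are stated as conjectures, and as far as we know
both were open already for ample families of VC-dimension 2.

In this paper, we answer the first question positively and the second one
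negatively. We show that families of VC-dimension $d$ have separating
partitions with the optimal parameter $O(d)$ (Theorem~\ref{thm:main}) and
padded partitions with parameter $O(d^2)$ (Corollary~\ref{cor:padded}). The
same holds in $L_p$ for families of functions of pseudo-dimension $d$
(Theorem~\ref{thm:Lp}). This extends the theorem of Campbell and Niblo to all
partial cubes of finite VC-dimension and leads to several metric
characterizations of VC classes, collected in Theorem~\ref{thm:char}. These
results cannot be obtained by bounding the Nagata dimension, because there is
an ample partial cube of VC-dimension 2 and infinite asymptotic dimension
(Theorem~\ref{thm:asdim}). The degrees of that graph are finite but unbounded,
and we leave open the case of bounded degrees.

The tools are classical. We combine the $\varepsilon$-net theorem \cite{HaWe}
with the correlated sampling of Broder \cite{Bro} and Kleinberg and Tardos
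\cite{KlTa}, and we refine partitions from large to small scales as in
\cite{Ba}. The dependence on $\mu(U)$ disappears because each set is
represented by a net drawn \emph{inside that set}, and because the family is
recentered at every scale. The negative result rests on the chromatic number of
iterated line digraphs \cite{HaEn}. Graphs of this type were used earlier to
obstruct covers of uniform spaces, see \cite{Ro}. Our families of paths are
close to the families of intervals on the lines of a projective plane in
\cite{AMY}.

\section{Preliminaries}

\subsection{Set families and their metrics}
The \emph{trace} of $\cS\subseteq 2^U$ on $Y\subseteq U$ is
$\cS|_Y:=\{A\cap Y:A\in\cS\}$. The set $Y$ is \emph{shattered} if
$\cS|_Y=2^Y$, and $\vcd(\cS)$ is the supremum of the sizes of the finite
shattered sets. The VC-dimension does not increase when we pass to a subfamily
or to a trace. It does not change when every $A\in\cS$ is replaced by
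$A\sd A_0$ for a fixed set $A_0$.

A \emph{weighted family} is a family $\cS$ of subsets of a finite set $U$
together with weights $\mu:U\to(0,\infty)$. Its metric is
$\rho(A,B):=\mu(A\sd B)$. This setting covers every finite family of measurable
sets with finite pairwise distances in an arbitrary measure space. Indeed,
consider the cells of the Venn diagram which have positive measure and lie in
some but not all members. Pick one point in each of them, weight it by the
measure of its cell, and take the trace on these points. Distances are
preserved, and members at distance zero become equal.

We use the following special case of the $\varepsilon$-net theorem.

\begin{theorem}[\cite{VaCh,HaWe}]\label{thm:net}
There is an integer $c\ge1$ with the following property. Let $\mathcal R$ be a
family of VC-dimension at most $k$, $k\ge1$, on a finite probability space.
Then, with probability at least $1/2$, a sequence of $ck$ independent random
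points meets every $R\in\mathcal R$ of probability greater than $1/8$.
\end{theorem}

A family of finite sets is a \emph{partial cube} if any two members $A,B$ are
joined by a sequence of $|A\sd B|$ steps within the family, each step adding or
removing one element. We identify it with the graph formed by these steps,
whose distance is $|A\sd B|$. A family on a finite set is \emph{ample} if it
has as many members as it has shattered sets. Ample families are partial cubes,
and their traces are ample \cite{La,BCDK}. A partial cube on an infinite ground
set is called ample if its traces on all finite sets are ample. We write $Q_d$
for the family of all subsets of a $d$-element set with unit weights.

\subsection{Random partitions}
Let $(M,\rho)$ be a finite metric space and let $B(x,r)$ denote the closed ball
of radius $r$ around $x$. For a partition $\cP$ of $M$, let $\cP(x)$ be the
part containing $x$. A random partition is \emph{$\Delta$-bounded} if its parts
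always have diameter at most $\Delta$. The space $M$ is
\emph{$\sigma$-separable} if for every $\Delta>0$ it has a $\Delta$-bounded
random partition $\cP$ such that
\[
 \Prob[\cP(x)\ne\cP(y)]\le \sigma\,\frac{\rho(x,y)}{\Delta}
 \qquad\text{for all }x,y\in M.
\]
It is \emph{$\alpha$-padded} if for every $\Delta>0$ it has a $\Delta$-bounded
random partition $\cP$ such that
\[
 \Prob[B(x,\Delta/\alpha)\subseteq\cP(x)]\ge \frac12
 \qquad\text{for all }x\in M.
\]

A metric space has \emph{Markov type 2 with constant $L$} \cite{Bal} if
\[
 \mathbb E\,\rho(f(Z_t),f(Z_0))^2\le L^2\,t\;\mathbb E\,\rho(f(Z_1),f(Z_0))^2
\]
for every stationary reversible Markov chain $(Z_t)$ with finitely many states,
every map $f$ from the states to the space, and every $t\ge1$. For
$0<\theta<1$, the \emph{$\theta$-snowflake} of $(M,\rho)$ is
$(M,\rho^\theta)$. We recall the main consequences of the existence of random
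partitions. All implicit constants are absolute.

\begin{theorem}\label{thm:known}
Let $M$ be a metric space with $n\ge2$ points, let $E$ be a Banach space, and
let $\sigma,\alpha\ge1$.
\begin{itemize}
\item[(i)] \cite{LeNa,Na} If $M$ is $\sigma$-separable, then every
$1$-Lipschitz map from a subset of $M$ to $E$ has an $O(\sigma)$-Lipschitz
extension to $M$.
\item[(ii)] \cite{LeNa} If $M$ is $\alpha$-padded, then every $1$-Lipschitz map
from $M$ to $E$ has an $O(\alpha)$-Lipschitz extension to any metric space
containing $M$.
\item[(iii)] \cite{KLMN} If $M$ is $\alpha$-padded, then it embeds into Hilbert
space with distortion $O(\sqrt{\alpha\log n})$.
\item[(iv)] \cite{LMN} If $M$ is $\alpha$-padded and $1/2\le\theta<1$, then its
$\theta$-snowflake embeds into Hilbert space with distortion
$O(\alpha/\sqrt{1-\theta})$.
\item[(v)] \cite{DLP} If $M$ is $\alpha$-padded, then it has Markov type 2 with
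constant $O(\alpha)$.
\end{itemize}
\end{theorem}

\subsection{Asymptotic dimension}
An \emph{$s$-chain} in a metric space is a finite sequence of points in which
consecutive points are at distance at most $s$. The space has \emph{asymptotic
dimension} at most $k$ if for every $s>0$ there are a number $R$ and a coloring
of the space with $k+1$ colors such that the ends of each monochromatic
$s$-chain are at distance at most $R$. The \emph{Nagata dimension} is defined
by requiring in addition that $R$ be proportional to $s$. It is therefore at
least the asymptotic dimension.

\section{Separating partitions}
The main result of this section and of the paper is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C\ge1$ such that every weighted family of
VC-dimension at most $d$, $d\ge1$, is $Cd$-separable.
\end{theorem}

\subsection{Halving the diameter}
It suffices to know how to divide the diameter of each subspace by two.

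\begin{lemma}\label{lem:iterate}
Let $M$ be a finite metric space. Suppose that for every $K>0$, every subset
$N\subseteq M$ of diameter at most $K$ has a $K/2$-bounded random partition
which separates any $x,y\in N$ with probability at most $\tau\rho(x,y)/K$. Then
$M$ is $\tau$-separable.
\end{lemma}

\begin{proof}
Fix $\Delta>0$ and an integer $J\ge0$ with $2^J\Delta\ge\diam(M)$. Let $\cP_J$
be the partition with one part. For $j=J,\ldots,1$, obtain $\cP_{j-1}$ by
partitioning each part of $\cP_j$ as in the hypothesis, with $K=2^j\Delta$ and
fresh randomness. Then $\cP_j$ is $2^j\Delta$-bounded for all $j$. The
probability that $x$ and $y$ are separated for the first time in $\cP_{j-1}$ is
at most $\tau\rho(x,y)/(2^j\Delta)$. Summing over $j\ge1$, we see that $\cP_0$
separates them with probability at most $\tau\rho(x,y)/\Delta$.
\end{proof}

Next we reduce to families whose members all have the same weight.

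\begin{lemma}\label{lem:equal}
Let $(\cS,\mu)$ be a nonempty weighted family of VC-dimension at most $d$ and
diameter at most $K$, where $K>0$. There are a weighted family $(\cS',\mu')$ of
VC-dimension at most $d+1$ and a bijection $A\mapsto A'$ from $\cS$ to $\cS'$
such that, for all $A,B\in\cS$,
\[
 \mu'(A')=K\qquad\text{and}\qquad \rho(A,B)\le\rho'(A',B')\le2\rho(A,B).
\]
\end{lemma}

\begin{proof}
Fix $A_0\in\cS$ and replace every $A$ by $A\sd A_0$. This preserves the metric
and the VC-dimension, and now $\mu(A)\le K$ for all $A\in\cS$. Let
$t_1<\dots<t_q$ be the positive values taken by $K-\mu(A)$, and let $t_0:=0$.
Add new elements $e_1,\ldots,e_q$ to the ground set, giving $e_i$ the weight
$t_i-t_{i-1}$, and set
\[
 A':=A\cup\{e_i:t_i\le K-\mu(A)\}.
\]
Then $\mu'(A')=K$ and $\rho'(A',B')=\rho(A,B)+|\mu(A)-\mu(B)|$, which gives the
two inequalities. The traces of $\cS'$ on the new elements form a chain.
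Therefore a set shattered by $\cS'$ contains at most one new element and at
most $d$ old ones.
\end{proof}

\begin{proposition}\label{prop:halve}
Let $(\cS,\mu)$ be a weighted family on $U$ of VC-dimension at most $k$,
$k\ge1$, such that $\mu(A)=K>0$ for all $A\in\cS$. Let $m:=ck$, with $c$ as in
Theorem~\ref{thm:net}. Then $\cS$ has a $K/2$-bounded random partition which
separates any $A,B\in\cS$ with probability at most $2m\rho(A,B)/K$.
\end{proposition}

\begin{proof}
Equip $U^m$ with the product measure $\mu^m$. For a tuple $T\in U^m$, let
$\cS_T:=\{B\in\cS:T\in B^m\}$. Call $T$ \emph{sharp} if any two members of
$\cS_T$ are at distance at most $K/2$. Note that this is a property of $T$ and
$\cS$ only. For $A\in\cS$, let $\cN(A)$ be the set of sharp tuples in $A^m$.

\begin{claim}\label{cl:many}
$\mu^m(\cN(A))\ge K^m/2$ for every $A\in\cS$.
\end{claim}

\begin{proof}
Consider $A$ with the probability measure $\mu/K$, and the family
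$\{A\setminus B:B\in\cS\}$. It consists of the complements in $A$ of the
members of $\cS|_A$, so its VC-dimension is at most $k$. By
Theorem~\ref{thm:net}, the tuples $T\in A^m$ which meet every set
$A\setminus B$ of weight greater than $K/8$ have total measure at least
$K^m/2$. Let $T$ be one of them and let $B\in\cS_T$. Since $T$ does not meet
$A\setminus B$, we have $\mu(A\setminus B)\le K/8$. Since $\mu(A)=\mu(B)$, it
follows that $\rho(A,B)=2\mu(A\setminus B)\le K/4$. Thus
$\cS_T\subseteq B(A,K/4)$, and $T$ is sharp.
\end{proof}

\begin{claim}\label{cl:lip}
$\mu^m(\cN(A)\sd\cN(B))\le mK^{m-1}\rho(A,B)$ for all $A,B\in\cS$.
\end{claim}

\begin{proof}
Because sharpness does not refer to a particular member of $\cS$, we have
$\cN(A)\setminus\cN(B)\subseteq A^m\setminus B^m$. A tuple of
$A^m\setminus B^m$ has at least one of its $m$ entries in $A\setminus B$, so
this set has measure at most $mK^{m-1}\mu(A\setminus B)$. Adding the same
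estimate with $A$ and $B$ exchanged proves the claim.
\end{proof}

Let $T_1,T_2,\ldots$ be independent random tuples with law $\mu^m/\mu(U)^m$.
For $A\in\cS$, let $i(A)$ be the least index $i$ with $T_i\in\cN(A)$. By
Claim~\ref{cl:many}, almost surely it exists for all $A$. Partition $\cS$
according to the value of $i(A)$. Each part is contained in $\cS_T$ for a sharp
tuple $T$, so the partition is $K/2$-bounded. Two members $A$ and $B$ are
separated exactly when the first tuple falling in $\cN(A)\cup\cN(B)$ belongs to
$\cN(A)\sd\cN(B)$. By the two claims, this event has probability
\[
 \frac{\mu^m(\cN(A)\sd\cN(B))}{\mu^m(\cN(A)\cup\cN(B))}
 \le\frac{mK^{m-1}\rho(A,B)}{K^m/2}=\frac{2m\,\rho(A,B)}{K}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a nonempty subfamily of diameter at most $K$. Apply
Lemma~\ref{lem:equal} to it, partition the resulting family by
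Proposition~\ref{prop:halve} with $k=d+1$, and pull the partition back. Since
$\rho\le\rho'$, the result is $K/2$-bounded. Since $\rho'\le2\rho$, it
separates $A$ and $B$ with probability at most $4c(d+1)\rho(A,B)/K$. By
Lemma~\ref{lem:iterate}, the theorem holds with $C=8c$.
\end{proof}

\subsection{A lower bound}
The hypercube shows that Theorem~\ref{thm:main} is optimal up to the value of
$C$. We include the standard argument.

\begin{proposition}\label{prop:cube}
If $Q_d$ is $\sigma$-separable, then $\sigma\ge d/20$. If $Q_d$ is
$\alpha$-padded, then $\alpha\ge d/10$.
\end{proposition}

\begin{proof}
Let $\Delta:=d/10$. A set $X\subseteq Q_d$ of diameter at most $\Delta$ lies in
a Hamming ball of radius $d/10$. The binary entropy of $1/10$ is less than
$0.47$, whence $|X|\le2^{0.47d}$. By the edge-isoperimetric inequality
\cite{Har}, $X$ spans at most $\frac12|X|\log_2|X|\le0.47\cdot\frac d2|X|$
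edges. So every $\Delta$-bounded partition cuts more than half of the $d2^{d-1}$
edges of $Q_d$. Consequently, for each $\Delta$-bounded random partition some
edge $xy$ is cut with probability greater than $1/2$. This gives
$\sigma/\Delta>1/2$. It also shows that $B(x,1)\subseteq\cP(x)$ has probability
less than $1/2$, which gives $\Delta/\alpha<1$.
\end{proof}

\subsection{Families of functions}
The \emph{pseudo-dimension} of a family $\cF$ of real functions on $U$ is the
VC-dimension of the family of sets $S_f:=\{(u,t)\in U\times\mathbb R:t<f(u)\}$,
$f\in\cF$. It does not change if a fixed function is added to all members of
$\cF$, or if they are all composed with an increasing bijection of $\mathbb R$.
We pass from $L_1$ to $L_p$ by the Mazur map, which was used for random
partitions of subsets of $L_p$ in \cite{KrPe,NaRe}.

\begin{theorem}\label{thm:Lp}
Let $\mu$ be a $\sigma$-finite measure and let $1\le p<\infty$. Every finite
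family $\cF$ of $p$-integrable functions of pseudo-dimension at most $d$,
$d\ge1$, is $p4^pCd$-separable in the metric of $L_p(\mu)$.
\end{theorem}

\begin{proof}
The measure of $S_f\sd S_g$ with respect to the product of $\mu$ and the
Lebesgue measure is $\|f-g\|_1$. So by Theorem~\ref{thm:main}, every finite
family of integrable functions of pseudo-dimension at most $d$ is
$Cd$-separable in $L_1(\mu)$.

Let $N\subseteq\cF$ be nonempty of diameter at most $K$ in $L_p(\mu)$. After
subtracting a fixed member, we can assume that $\|f\|_p\le K$ for all $f\in N$.
Set $\varphi(a):=\sign(a)|a|^p$. For real $a,b$ we have
\[
 2^{1-p}|a-b|^p\le|\varphi(a)-\varphi(b)|\le p|a-b|\,(|a|^{p-1}+|b|^{p-1}).
\]
Integrating and using H\"older's inequality, we obtain for $f,g\in N$
\begin{equation}\label{eq:mazur}
 2^{1-p}\|f-g\|_p^p\le\|\varphi\circ f-\varphi\circ g\|_1
 \le2pK^{p-1}\|f-g\|_p .
\end{equation}
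The family $\{\varphi\circ f:f\in N\}$ has pseudo-dimension at most $d$. Take
its random partition in $L_1(\mu)$ at the scale $2^{1-2p}K^p$ and pull it back
to $N$. By the left inequality in \eqref{eq:mazur}, the parts have diameter at
most $K/2$ in $L_p(\mu)$. By the right one, $f$ and $g$ are separated with
probability at most
\[
 Cd\,\frac{2pK^{p-1}\|f-g\|_p}{2^{1-2p}K^p}=p4^pCd\,\frac{\|f-g\|_p}{K}.
\]
Lemma~\ref{lem:iterate} concludes the proof.
\end{proof}

\section{Padded partitions and embeddings}
The partitions of Proposition~\ref{prop:halve} need not be padded. For example,
if all sets $A\setminus\{u\}$, $u\in A$, belong to the family, then every tuple
drawn in $A$ is missed by a set close to $A$. In this section, we repair this by
using separating partitions at two scales. The argument is valid in any metric
space, and is in the spirit of the pointwise inequalities of Haj{\l}asz
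\cite{Haj}.

\begin{lemma}\label{lem:padded}
A finite $\sigma$-separable metric space $M$, $\sigma\ge1$, is
$64\sigma^2$-padded.
\end{lemma}

\begin{proof}
Fix $\Delta>0$ and set $s:=\Delta/(64\sigma^2)$ and $r:=4\sigma s$. Let $\cQ$
and $\cP$ be random partitions witnessing $\sigma$-separability at the scales
$r$ and $\Delta/2$, respectively. Fix a point $z(X)\in X$ in every nonempty set
$X\subseteq M$, and let $\nu_x$ be the law of $z(\cQ(x))$. The measure $\nu_x$
is supported on $B(x,r)$. If $\rho(x,y)\le2s$, then $\cQ(x)=\cQ(y)$ with
probability at least $1-2\sigma s/r=1/2$, and thus
\begin{equation}\label{eq:overlap}
 \sum_{z\in M}\min\{\nu_x(z),\nu_y(z)\}\ge\frac12 .
\end{equation}

Given an outcome of $\cP$, call $x$ \emph{stable} if
$\nu_x(M\setminus\cP(x))<1/4$. Each point of $B(x,r)$ is separated from $x$ by
$\cP$ with probability at most $2\sigma r/\Delta=1/8$. Hence the expectation of
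$\nu_x(M\setminus\cP(x))$ is at most $1/8$. By Markov's inequality, $x$ is
stable with probability at least $1/2$.

We assert that two stable points $x,y$ with $\rho(x,y)\le2s$ lie in the same
part of $\cP$. Otherwise every point of $M$ lies outside $\cP(x)$ or outside
$\cP(y)$. Then the sum in \eqref{eq:overlap} is at most
$\nu_x(M\setminus\cP(x))+\nu_y(M\setminus\cP(y))<1/2$, a contradiction.

For each part $X$ of $\cP$, let $X^+$ be the union of the balls $B(x,s)$ over
the stable points $x\in X$. By the assertion, these sets are pairwise disjoint.
Their diameter is at most $\Delta/2+2s\le\Delta$. The nonempty sets $X^+$ and
the remaining singletons form a $\Delta$-bounded partition, in which the ball
of radius $s$ around each stable point is contained in one part.
\end{proof}

Combining Theorem~\ref{thm:main}, Lemma~\ref{lem:padded}, and
Theorem~\ref{thm:known}, we get:

\begin{corollary}\label{cor:padded}
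Let $\cS$ be a weighted family with $n\ge2$ members and VC-dimension at most
$d$. Then $\cS$ is $O(d^2)$-padded. Moreover:
\begin{itemize}
\item[(i)] Banach-valued $1$-Lipschitz maps extend from any subfamily to $\cS$
with constant $O(d)$, and from $\cS$ to any larger metric space with constant
$O(d^2)$;
\item[(ii)] $\cS$ embeds into Hilbert space with distortion $O(d\sqrt{\log n})$;
\item[(iii)] for $1/2\le\theta<1$, the $\theta$-snowflake of $\cS$ embeds into
Hilbert space with distortion $O(d^2/\sqrt{1-\theta})$;
\item[(iv)] $\cS$ has Markov type 2 with constant $O(d^2)$.
\end{itemize}
The same holds for the families of Theorem~\ref{thm:Lp}, with constants
depending on $p$.
\end{corollary}

Recall that the \emph{Hilbert compression} of an unbounded graph is the supremum
of the numbers $\theta$ for which there is a Lipschitz map $F$ from its vertices
to Hilbert space with $\|F(x)-F(y)\|\ge\rho(x,y)^\theta$ for all $x,y$. An
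isometric embedding into a hypercube gives only the exponent $1/2$.

\begin{corollary}\label{cor:compression}
Every unbounded partial cube of finite VC-dimension has Markov type 2 and
Hilbert compression 1.
\end{corollary}

\begin{proof}
Corollary~\ref{cor:padded} applies to all finite sets of vertices, with the same
constants. Markov type is a condition on finite subsets. By the usual
ultraproduct argument, a metric space embeds into Hilbert space with distortion
$D$ if all its finite subsets do. Hence for every $\theta\in[1/2,1)$ there are a
map $F$ and a number $D$ with
$\rho(x,y)^\theta\le\|F(x)-F(y)\|\le D\rho(x,y)^\theta$. As nonzero distances
are at least 1, this map is $D$-Lipschitz.
\end{proof}

\section{Ample partial cubes of infinite asymptotic dimension}
In this section, we show that the random partitions above cannot be replaced by
colorings with a bounded number of colors. Since families of VC-dimension 1
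embed into trees, the dimension in the following theorem is the smallest
possible.

\begin{theorem}\label{thm:asdim}
There is a locally finite ample partial cube of VC-dimension $2$ whose
asymptotic dimension, and hence whose Nagata dimension, is infinite.
\end{theorem}

\subsection{Families of paths}
Let $K\ge2$ and let $H$ be a finite graph of girth at least $2K$ with at least
one edge. Denote by $\Pi(H,K)\subseteq2^{V(H)}$ the family consisting of the
empty set and of the vertex sets of all paths of $H$ with at most $K$ vertices.

\begin{lemma}\label{lem:paths}
$\Pi(H,K)$ is ample and has VC-dimension $2$.
\end{lemma}

\begin{proof}
Two distinct paths with the same ends and at most $K$ vertices each would
contain a cycle of length at most $2K-2$. So two vertices at distance at most
$K-1$ are joined by a unique such path. These paths have no chords, thus they
are determined by their vertex sets.

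A shattered triple would be contained in a member of the family, say with $b$
between $a$ and $c$ on the path. By uniqueness, each member containing $a$ and
$c$ contains $b$. Therefore no triple is shattered. The family contains the
empty set and all singletons, so a pair is shattered exactly when it is
contained in a member, that is, when its two vertices are at distance at most
$K-1$. Consequently, mapping each path to the set of its ends, and the empty set
to itself, is a bijection between the members and the shattered sets.
\end{proof}

\subsection{Colorings of paths}

\begin{proposition}\label{prop:color}
For all integers $N\ge1$ and $K\ge2$ there is a finite graph $H$ of girth at
least $2K$ such that every coloring of $\Pi(H,K)$ with $N$ colors has a
monochromatic $2$-chain whose ends are at distance $2K$.
\end{proposition}

\begin{proof}
Set $a_K:=NK$ and $a_j:=2^{a_{j+1}}$ for $j=K-1,\ldots,1$. By a theorem of
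Erd\H{o}s \cite{Er}, there is a finite graph $H$ of girth at least $2K$ and
chromatic number greater than $a_1$. Order its vertices linearly, and call a
path $(v_1,\ldots,v_j)$ \emph{increasing} if $v_1<\dots<v_j$. Let $D_j$ be the
digraph whose nodes are the increasing paths with $j$ vertices, with an arc from
$(v_1,\ldots,v_j)$ to $(v_2,\ldots,v_{j+1})$ for every increasing path
$(v_1,\ldots,v_{j+1})$. Each $D_j$ is acyclic, and $D_1$ is an orientation of
$H$. The next claim is the classical bound for line digraphs \cite{HaEn}.

\begin{claim}\label{cl:line}
If $D_{j+1}$ has a proper coloring with $a$ colors, then $D_j$ has a proper
coloring with $2^a$ colors.
\end{claim}

\begin{proof}
Assign to a node $(v_1,\ldots,v_j)$ of $D_j$ the set of colors of all nodes of
$D_{j+1}$ of the form $(v_1,\ldots,v_j,w)$. Consider the arc of $D_j$ given by
an increasing path $P=(v_1,\ldots,v_{j+1})$. The color of $P$ belongs to the set
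assigned to the tail of this arc. It does not belong to the set assigned to the
head, because every node $(v_2,\ldots,v_{j+1},w)$ is an out-neighbor of $P$ in
$D_{j+1}$.
\end{proof}

A coloring of $\Pi(H,K)$ with $N$ colors induces a coloring of the nodes of
$D_K$. Suppose by way of contradiction that $D_K$ has no monochromatic directed
path with $K$ arcs. For a node $P$, let $h(P)\in\{0,\ldots,K-1\}$ be the largest
number of arcs of a monochromatic directed path starting at $P$. If there is an
arc from $P$ to a node $P'$ of the same color, then $h(P)>h(P')$. So the pairs
formed by the color of $P$ and $h(P)$ define a proper coloring of $D_K$ with
$a_K$ colors. Applying Claim~\ref{cl:line} $K-1$ times, we obtain a proper
coloring of $H$ with $a_1$ colors, contrary to the choice of $H$.

Thus $D_K$ has a monochromatic directed path with $K$ arcs. Its nodes are the
sets $\{v_i,\ldots,v_{i+K-1}\}$, $i=1,\ldots,K+1$, for some increasing path
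$(v_1,\ldots,v_{2K})$. Consecutive sets are at distance 2. The first and the
last one are disjoint, so they are at distance $2K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asdim}]
For $k\ge1$, let $\cS_k:=\Pi(H_k,k+1)$, where $H_k$ is given by
Proposition~\ref{prop:color} with $N=k$ and $K=k+1$, and the graphs $H_k$ are
disjoint. Take new elements $r_1,r_2,\ldots$, let
$R_k:=\{r_1,\ldots,r_{k-1}\}$, and set
\[
 \cS:=\{R_k\cup P:k\ge1,\ P\in\cS_k\}.
\]
As a graph, $\cS$ is a ray with a copy of the finite graph $\cS_k$ attached at
its $k$th vertex. In particular, it is locally finite.

Let $\cS^\ell$ be the subfamily obtained by requiring $k\le\ell$. A member
containing a vertex of $H_k$ has a prescribed trace outside $V(H_k)$, and the
sets $R_k$ form a chain. Therefore the sets shattered by $\cS^\ell$ are the
empty set, the singletons $\{r_1\},\ldots,\{r_{\ell-1}\}$, and the nonempty sets
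shattered by one of $\cS_1,\ldots,\cS_\ell$. By Lemma~\ref{lem:paths}, they have
size at most 2 and their number is
\[
 \ell+\sum_{k=1}^{\ell}(|\cS_k|-1)=|\cS^\ell|.
\]
So $\cS^\ell$ is ample of VC-dimension 2. Any two members of $\cS$ belong to
some $\cS^\ell$, and the trace of $\cS$ on a finite set equals that of
$\cS^\ell$ for large $\ell$. Hence $\cS$ is an ample partial cube of
VC-dimension 2.

Finally, consider a coloring of $\cS$ with finitely many colors, say $N$. For
every $k\ge N$, the isometric copy of $\cS_k$ contains a monochromatic $2$-chain
whose ends are at distance $2k+2$. Thus no number $R$ satisfies the definition
of asymptotic dimension for $s=2$.
\end{proof}

\section{Characterizations of VC classes}
We now put the previous results together. By a \emph{weighted trace} of a family
$\cS\subseteq2^U$ we mean a trace $\cS|_Y$ on a finite set $Y\subseteq U$,
equipped with arbitrary positive weights on $Y$.

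\begin{theorem}\label{thm:char}
For a set family $\cS$, the following conditions are equivalent:
\begin{itemize}
\item[(i)] $\cS$ has finite VC-dimension;
\item[(ii)] for some $\sigma$, all weighted traces of $\cS$ are
$\sigma$-separable;
\item[(iii)] for some $\alpha$, all weighted traces of $\cS$ are
$\alpha$-padded;
\item[(iv)] the weighted traces of $\cS$ have Markov type 2 with a common
constant;
\item[(v)] for every $\theta\in(1/2,1)$, the $\theta$-snowflakes of the weighted
traces of $\cS$ embed into Hilbert space with uniformly bounded distortion;
\item[(vi)] the property in \textup{(v)} holds for some $\theta\in(1/2,1)$.
\end{itemize}
Moreover, if $1\le\vcd(\cS)=d<\infty$, then the infimum of the numbers $\sigma$
in \textup{(ii)} lies between $d/20$ and $Cd$. On the other hand, these
conditions do not imply a common bound on the Nagata dimension and its control
constant for the weighted traces, even if $\cS$ is ample and $d=2$.
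\end{theorem}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is Theorem~\ref{thm:main}, and
(ii)$\Rightarrow$(iii) is Lemma~\ref{lem:padded}. By Theorem~\ref{thm:known},
(iii) implies (iv) and (v), and (v)$\Rightarrow$(vi) is trivial.

If $\cS$ shatters a set of size $d$, then $Q_d$ is one of its weighted traces.
For $d\ge2$, the simple random walk on $Q_d$ is after $d$ steps at expected
distance $\frac d2\bigl(1-(1-2/d)^d\bigr)\ge0.4d$ from its starting point. So
the Markov type 2 constant of $Q_d$ is at least $0.4\sqrt d$, which proves
(iv)$\Rightarrow$(i). By Enflo's inequality \cite{En}, for any map from $Q_d$ to
Hilbert space the sum of the squared lengths of the $2^{d-1}$ main diagonals is
at most the sum of the squared lengths of the $d2^{d-1}$ edges. Hence the
$\theta$-snowflake of $Q_d$ requires distortion at least $d^{\theta-1/2}$, which
proves (vi)$\Rightarrow$(i).

The bounds on $\sigma$ come from Proposition~\ref{prop:cube} and
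Theorem~\ref{thm:main}. For the last assertion, take the family $\cS$
constructed in the proof of Theorem~\ref{thm:asdim}. Its trace on $V(H_k)$ is
$\cS_k$, and Proposition~\ref{prop:color} applies.
\end{proof}

\section{Final remarks}
We showed that the VC-dimension governs the random partitions of a set family at
all scales, while it does not govern its covers of bounded multiplicity. Two
points remain unresolved. The first one is quantitative. The separation
parameter is of order exactly $d$, but for the padding parameter we only have
the lower bound $d/10$ and the upper bound $O(d^2)$. We also do not know whether
the factor $\sqrt{\log n}$ in Corollary~\ref{cor:padded}(ii) is needed for fixed
$d$.

The second point concerns the degrees. The proof of Proposition~\ref{prop:color}
uses graphs of huge chromatic number, and therefore of huge degree. It gives no
information on the case relevant to finitely generated groups, for which we
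propose the following statement. It holds for median graphs by \cite{Wr}.

\begin{conjecture}
Every partial cube of bounded degree and VC-dimension $d$ has asymptotic
dimension at most $d$.
\end{conjecture}

\end{document}
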